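\documentclass[12pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{df}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{On conservative complex H\'enon maps with infinitely many cycles of Siegel balls.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider volume-preserving complex H\'enon maps near symmetric homoclinic tangencies. We prove that for every $\delta$ on the unit circle
satisfying the Brjuno condition, there are quadratic H\'enon maps of Jacobian $\delta$ with infinitely many cycles of Siegel balls.
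The corresponding parameters form a set of positive Hausdorff dimension. The same is true in every higher degree.
\end{abstract}

\section{Introduction.}

This paper concerns the Fatou components of complex H\'enon maps
$$
f(x,y)=(y,\;p(y)-\delta x),\qquad (x,y)\in\C^2,\quad \deg p\geq2,
$$
in the conservative case $|\delta|=1$. We ask whether the number of cycles of such components must be finite, and we show that it need not be,
even for quadratic $p$.

In one variable finiteness is classical: a polynomial of degree $d$ has at most $d-1$ non-repelling cycles in $\C$, see~\cite{Sh87}.
For dissipative H\'enon maps it fails because of homoclinic tangencies. Their unfoldings contain cascades of sinks~\cite{GaS}, and
infinitely many sinks can coexist~\cite{N74,R83,Bu97,BMP}. The parameters where this happens form a set of positive Hausdorff
dimension~\cite{W90,BDS}. Even wandering components occur~\cite{BB}.

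A conservative map has no sinks. Let $K$ be the compact set of points with bounded two-sided orbits. The bounded Fatou components are the
components of the interior of $K$. They are periodic, and each of them is a rotation domain~\cite{FM,BS}. Such a component is called a
{\em Siegel ball} if it contains a linearizable periodic point whose multipliers $\nu_1,\nu_2$ lie on the unit circle and are multiplicatively
independent. One cycle of Siegel balls is obtained by prescribing the multipliers of a fixed point. Simultaneous Siegel balls of periods one
and two are pointed out in~\cite{CD}. Rotation domains without periodic points were found numerically by Ushiki and constructed by
Krikorian~\cite{Kr}. We refer to~\cite{Bed,X} for open problems in this area. To our knowledge, it has remained open whether a
conservative H\'enon map of any degree can have infinitely many Fatou components.

There are two difficulties. First, each cycle with $|\nu_1|=|\nu_2|=1$ should impose one more equation on finitely many parameters.
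Real area-preserving maps escape this count, but their elliptic points have the resonance $\nu_1\nu_2=1$.
Second, the arithmetic conditions for linearizability hold only on meagre sets, so the Baire argument used for sinks is not available.

The first difficulty is removed by an antiholomorphic reversing symmetry, which was introduced in this context by Ushiki,
see~\cite{Bed,Kr}. To make many elliptic orbits coexist we use the approach of Delshams, M.~Gonchenko and S.~Gonchenko~\cite{DGG},
which develops~\cite{GS,GG}. They rescale the first return maps near a tangency of a real area-preserving map to conservative H\'enon
maps with parameter
$$
M\approx \mathrm{const}\cdot\lambda^{-2n}\bigl(\mu+\lambda^n\alpha\bigr)+O(1).
$$
Here $\mu$ splits the tangency, $\lambda$ is the stable multiplier and $\alpha$ is determined by the homoclinic orbit. At the
{\em global resonance} $\alpha=0$, the windows of elliptic orbits can overlap the tangency itself. In our setting the term $\lambda^n\alpha$ becomes
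the real part of a complex number whose argument turns like $\frac n2\arg\delta$. So it can be cancelled by a slight rotation of the Jacobian.
This gives an arc of Jacobians for which the quadratic family has a tangency and an elliptic orbit at the same time.
Now let $\delta$ be fixed. The $n$-th return map has Jacobian $\delta^n$, which falls in this arc for suitable $n$. Hence the rescaling can be
repeated indefinitely, and every step leaves an elliptic orbit behind.

Nested windows have long been used to produce sinks and to estimate dimension~\cite{R83,W90,BDS}. Here the dimension estimate resolves the
second difficulty. Our parameters form a set of positive dimension, while those where some elliptic orbit violates the Brjuno condition form
a set of dimension zero.

The plan is the following.

In {\em Section}~\ref{sec:st} we write the maps as reversible recurrences and state Lemma~\ref{lm:tan}, which provides a symmetric tangency for
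every Jacobian.

In {\em Sections}~\ref{sec:resc} and~\ref{sec:res} we prove the rescaling lemma and find the resonance.

In {\em Section}~\ref{sec:casc} we construct the nested cascades. The main result, Theorem~\ref{th:main}, is deduced in
{\em Section}~\ref{sec:sieg}.

{\em Section}~\ref{sec:proof} contains the proof of Lemma~\ref{lm:tan}. No step is computer-assisted.

\section{Statement of the problem and preliminary constructions.}\label{sec:st}

Let $\beta=e^{i\theta}$, let $a\in\R$, and let $P$ be a real polynomial. We study the H\'enon maps
\begin{equation}
f_a(x,y)=\bigl(y,\;\beta(a-P(y))-\beta^2x\bigr),
\label{eq:f}
\end{equation}
whose Jacobian is $\delta=\beta^2$. The main case is $P(y)=y^2$. All Jacobians on the unit circle are obtained with $|\theta|\le\pi/2$.
Complex conjugation changes $\theta$ to $-\theta$, so it is enough to treat $0\le\theta\le\pi/2$.
The orbits of $f_a$ are given by the sequences satisfying
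\begin{equation}
\beta x_{j-1}+P(x_j)+\bar\beta x_{j+1}=a .
\label{eq:rec}
\end{equation}
A bar always denotes complex conjugation. Together with $(x_j)$, the sequence $(\bar x_{-j})$ solves~(\ref{eq:rec}).

\subsection{Reversible recurrences.}

Let $\cB$ be the Banach space of bounded holomorphic functions $E(x,y,z)$ on the polydisc $|x|,|y|,|z|<L$, with the supremum norm.
The large constant $L$ is fixed after Lemma~\ref{lm:tan}. Let $\cB_\R$ be the real subspace of {\em reversible} functions, defined by
$$
E(\bar z,\bar y,\bar x)=\overline{E(x,y,z)} .
$$
It contains the functions
$$
H_{\theta,a}(x,y,z)=e^{i\theta}x+y^2+e^{-i\theta}z-a,\qquad \theta,a\in\R .
$$
We only use functions $E$ within distance $0.01$ of some $H_{\theta,a}$. By the Cauchy estimates, $E_x,E_y,E_z$ then differ from
$e^{i\theta},2y,e^{-i\theta}$ by at most $0.01$ when $|x|,|y|,|z|\le L-1$.

An {\em orbit} of $E$ is a sequence with $|x_j|\le L-1$ and $E(x_{j-1},x_j,x_{j+1})=0$. Its variational equation
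$$
E_x\eta_{j-1}+E_y\eta_j+E_z\eta_{j+1}=0
$$
has a two-dimensional space of solutions. The Wronskian $W_j=\zeta_j\eta_{j+1}-\zeta_{j+1}\eta_j$ of two solutions satisfies
\begin{equation}
E_zW_j=E_xW_{j-1}.
\label{eq:wr}
\end{equation}
The {\em multipliers} of a $k$-periodic orbit are the eigenvalues of the shift by $k$ on this space. For~(\ref{eq:rec}) they are the
eigenvalues of $Df_a^k$. By~(\ref{eq:wr}), their product equals the product of $E_x/E_z$ over the period. We say that $E$ {\em has Jacobian}
$\delta$ if this product is $\delta^k$ for all $k$ and all $k$-periodic orbits.

\begin{df}
A periodic orbit is {\em neutral} if both multipliers have modulus one. It is {\em elliptic} if it is neutral, symmetric
(that is, $x_{-j}=\bar x_j$), and its multipliers differ from each other and from $1$.
\end{df}

{\em Elliptic orbits persist under small perturbations in $\cB_\R$.} Indeed, the orbit has a unique continuation, since $1$ is not a multiplier.
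By uniqueness the continuation is symmetric. Then $\eta_j\mapsto\bar\eta_{-j}$ acts on the solutions of the variational equation, so the pair of
multipliers is invariant under $\nu\mapsto1/\bar\nu$. They are close to two distinct points of the unit circle, so each of them lies on the circle.

For $M>0$ the constant orbits of $H_{\vartheta,M}$ are the two simple real roots of $y^2+2y\cos\vartheta=M$. Their multipliers are
$e^{i\vartheta}e^{\pm i\psi}$ with $\cos\psi=-y$, and they differ from $1$ because the roots are simple. For $M=1/2$ one root has $|y|\le1/\sqrt2$.
By compactness of the circle of values of $\vartheta$, we obtain:
\begin{equation}
\begin{array}{l}
\mbox{every $E\in\cB_\R$ close enough to the set $\{H_{\vartheta,1/2}:\vartheta\in\R\}$}\\
\mbox{has a real constant elliptic orbit.}
\end{array}
\label{eq:half}
\end{equation}

\subsection{Orbits near a symmetric homoclinic orbit.}

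Let $H=H_{\theta,a_0}$ satisfy the following condition.

\begin{itemize}
\item[{\bf A.}] $H$ has an orbit $x^*$ with $x^*_{-j}=\bar x^*_j$, $|x^*_0|\le1/2$ and $|x^*_j|\ge5/4$ for $j\ne0$. Moreover,
$x^*_j-o_j\to0$ as $j\to+\infty$, where $o$ is an orbit with $o_{j+1}=\bar o_j$.
\end{itemize}

Thus $x^*$ is homoclinic to a fixed point or to an orbit of period two. Following Shilnikov's method~\cite{S67}, we describe one round along
$x^*$ by a boundary value problem. {\em From now on $n$ is a large odd integer.} Put $x^n_j=x^*_j$ for $0\le j<n/2$ and
$x^n_j=\bar x^*_{n-j}$ for $n/2<j\le n$. Since $\bar o_{n-j}=o_j$, this sequence satisfies the equations of $H$ for $0<j<n$ up to an error that
tends to zero as $n\to\infty$.

The linearization of these equations, with fixed ends, has diagonal entries of modulus at least $5/2$ and off-diagonal entries of modulus $1$.
So its inverse has norm at most $2$ in the supremum norm. The contraction principle now gives a ball $\cU\subset\cB$ centred at $H$ and a small disc $V$
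centred at $x_0^*$, both independent of $n$, with the following property. For $E\in\cU$ and $u,v\in V$ there is a unique orbit segment
$$
\xi_j(u,v),\quad 0\le j\le n,\qquad \xi_0=u,\quad \xi_n=v,
$$
within $0.01$ of $x^n$. In the same way there is a unique half-orbit $w_j(u)$, $j\ge0$, with $w_0=u$, within $0.01$ of $x^*$.
Both depend holomorphically on $E$ and the boundary values. For $E\in\cU_\R=\cU\cap\cB_\R$, uniqueness gives
\begin{equation}
\xi_{n-j}(u,v)=\overline{\xi_j(\bar v,\bar u)} .
\label{eq:sym}
\end{equation}

Below, the constants $C$ and the symbols $O(\cdot)$, $o(1)$ are uniform in $E$ and $n$. We reduce $\cU$ and $V$ finitely many times, in particular
to apply the Cauchy estimates.

Call a linear recurrence $A_j\eta_{j-1}+B_j\eta_j+C_j\eta_{j+1}=0$ {\em dominated} if $|A_j|,|C_j|\in[0.99,1.01]$ and $2.4\le|B_j|\le2L$.
A solution with $\eta_0=0$ satisfies
\begin{equation}
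\eta_j=q_j\eta_{j+1},\qquad q_0=0,\quad q_j=-\frac{C_j}{B_j+A_jq_{j-1}} .
\label{eq:q}
\end{equation}
By induction, $C^{-1}\le|q_j|\le\kappa:=3/5$ for $j\geq 1$. Also, the map $q_{j-1}\mapsto q_j$ has Lipschitz constant less than $1/3$ on $|q|\le\kappa$.
The variational equation along $\xi$ is dominated. Therefore
\begin{equation}
\partial_v\xi_1=q_1q_2\cdots q_{n-1},
\label{eq:prod}
\end{equation}
where the factors are holomorphic in $(E,u,v)$. The difference $\xi_j-w_j$ solves a dominated recurrence for $1\le j<n/2$, whose coefficients are
averages of the derivatives of $E$. Hence
\begin{equation}
\xi_1(u,v)-w_1(u)=O(\kappa^{n/2}).
\label{eq:conv}
\end{equation}

\subsection{Symmetric tangencies.}

For $E\in\cU_\R$ put
$$
\Phi_E(u)=E\bigl(\overline{w_1(\bar u)},\,u,\,w_1(u)\bigr).
$$
This function is holomorphic, and it is real for real $u$. Its real zeros correspond to symmetric homoclinic orbits, and $\Phi_H(x^*_0)=0$.
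The condition of quadratic tangency is

\begin{itemize}
\item[{\bf B.}] $\Phi_H'(x_0^*)=0$ and $\Phi_H''(x_0^*)>0$.
\end{itemize}

Then $\Phi_E$ has a unique critical point $s(E)$ near $x_0^*$, and it is real. We define the {\em splitting parameter}
$\mu(E)=-\Phi_E(s(E))$. It is a smooth function on $\cU_\R$ with bounded derivative. The last condition is

\begin{itemize}
\item[{\bf C.}] The function $a\mapsto\mu(H_{\theta,a})$ changes sign at $a_0$.
\end{itemize}

\begin{lm}\label{lm:tan}
For every $\theta\in[0,\pi/2]$ there is a real $a_0$ for which {\bf A}, {\bf B} and {\bf C} hold (with any sufficiently large $L$).
For $\theta=0$ one can require in addition that $a_0>0$, that $x^*$ is real, and that
$$
x_1^*>2,\qquad x_j^*<-2\ \mbox{ for } j\ge2,\qquad \partial_a\mu(H_{0,a})\big|_{a=a_0}>0 .
$$
\end{lm}

We prove this lemma in Section~\ref{sec:proof}. Only two tangencies will be used: the one for the given $\theta$, and the one for $\theta=0$, which we
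call the {\em real tangency}. We fix $L$ so that both homoclinic orbits lie in $|x|\le L-2$. We require the same of the constant orbits of all $H_{\vartheta,M}$ with
$0<M\le a_0+1$, where $a_0$ is the parameter of the real tangency.

\section{The rescaling lemma.}\label{sec:resc}

Assume {\bf A} and {\bf B}, and let $E\in\cU_\R$. Two segments $\xi(x,y)$ and $\xi(y,z)$ fit together into an orbit segment exactly when
$$
G_n(x,y,z):=E\bigl(\xi_{n-1}(x,y),\,y,\,\xi_1(y,z)\bigr)=0 .
$$
This is the equation of the first return map. By~(\ref{eq:sym}), $G_n$ is reversible. By~(\ref{eq:conv}), $G_n(x,y,z)\to\Phi_E(y)$ uniformly
on $V^3$. So the function $s\mapsto\partial_yG_n(s,s,s)$, which is real for real $s$, has a unique zero $s_n$ near $s(E)$. This zero is simple and real,
and $s_n\to s(E)$. Evaluating at $(s_n,s_n,s_n)$, we put
$$
\mu_n=-G_n,\qquad \gamma_n=\tfrac12\,\partial_y^2G_n,\qquad b_n=|b_n|e^{i\vartheta_n}=\partial_xG_n .
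$$
By reversibility, $\mu_n$ and $\gamma_n$ are real and $\partial_zG_n=\bar b_n$. Clearly,
\begin{equation}
\mu_n=\mu(E)+o(1),\qquad C^{-1}\le\gamma_n\le C .
\label{eq:mun}
\end{equation}
With $r_n=|b_n|/\gamma_n$, define
$$
\cR_n^\pm E\,(X,Y,Z)=\frac{G_n(s_n\pm r_nX,\;s_n\pm r_nY,\;s_n\pm r_nZ)}{\gamma_nr_n^2},
\qquad M_n=\frac{\gamma_n\mu_n}{|b_n|^2}.
$$
The next statement is a holomorphic reversible counterpart of the rescaling lemma of~\cite{DGG}.

\begin{lm}\label{lm:resc} {\sf [Rescaling lemma]}
For all large odd $n$ and all $E\in\cU_\R$, the functions $\cR_n^\pm E$ belong to $\cB_\R$, and the following holds.
\begin{itemize}
\item[{\rm (i)}] $C^{-n}\le|b_n|\le C\kappa^n$, and
$$
\cR_n^+E=H_{\vartheta_n,M_n}+O(n\kappa^n),\qquad \cR_n^-E=H_{\vartheta_n+\pi,M_n}+O(n\kappa^n).
$$
\item[{\rm (ii)}] If $E=H_{\theta,a}$, then $e^{2i\vartheta_n}=e^{2in\theta}$.
\item[{\rm (iii)}] An orbit of $\cR_n^\pm E$ of minimal period $k$ lifts to an orbit of $E$ of minimal period $nk$ with the same multipliers.
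Symmetric orbits lift to symmetric orbits. If $E$ has Jacobian $\delta$, then $\cR_n^\pm E$ has Jacobian $\delta^n$.
\item[{\rm (iv)}] The maps $\cR_n^\pm:\cU_\R\to\cB_\R$ are $C^1$, and their derivatives are bounded by a constant depending only on $n$.
\end{itemize}
\end{lm}

\begin{proof}
(i) By~(\ref{eq:prod}), $\partial_zG_n=E_z\,q_1\cdots q_{n-1}$. This gives the bounds for $b_n$. Each of the $n$ factors is holomorphic and has modulus
bounded above and below, so the logarithmic derivatives of $\partial_zG_n$ are $O(n)$. Therefore $\partial_zG_n=\bar b_n(1+O(nr_n))$ on the polydisc of
radius $Lr_n$ around $(s_n,s_n,s_n)$. By reversibility, $\partial_xG_n=b_n(1+O(nr_n))$ there. Integrating in $x$ and $z$, and expanding in $y$, we get
$$
G_n(s_n+r_nX,s_n+r_nY,s_n+r_nZ)=-\mu_n+\gamma_nr_n^2Y^2+r_n(b_nX+\bar b_nZ)+O(nr_n^3).
$$
It remains to divide by $\gamma_nr_n^2=r_n|b_n|$. The other sign is treated in the same way. Reversibility is preserved because $s_n$, $r_n$ and $\gamma_n$ are real.

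(ii) Apply~(\ref{eq:wr}) to $\zeta=\partial_u\xi$ and $\eta=\partial_v\xi$ at $u=v=s_n$. Here $W_0=\eta_1$ and $W_{n-1}=\zeta_{n-1}$.
So $\zeta_{n-1}=\beta^{2(n-1)}\eta_1$, and $b_n/\bar b_n=\beta\zeta_{n-1}/(\bar\beta\eta_1)=\beta^{2n}$.

(iii) Given an orbit $(X_i)$, put $x_{ni}=s_n\pm r_nX_i$ and join these values by the segments $\xi$. We obtain an orbit of $E$. By~(\ref{eq:sym}), it is symmetric
if $(X_i)$ is. The inequality $|x_j|<1$ holds exactly when $n$ divides $j$, so the minimal period is multiplied by $n$. Differentiating the segments
gives an injective linear map between the two-dimensional solution spaces of the variational equations. It conjugates the shift by $k$ to the shift by
$nk$. So the multipliers agree, and the assertion on Jacobians follows.

(iv) The function $G_n$ is bounded and holomorphic in $(E,x,y,z)$. By the Cauchy estimates and the implicit function theorem, $s_n$, $\gamma_n$ and $b_n$ are
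$C^1$ functions of $E$ with bounded derivatives. Also, $r_n\ge C^{-n-1}$, and $G_n$ is evaluated on a fixed compact subset of $V^3$.
\end{proof}

\section{Resonance in the two parameter unfolding of the real tangency.}\label{sec:res}

In this section $H=H_{0,a_0}$ is the real tangency. We first find the leading term of $\mu-\mu_n$.

\begin{lm}\label{lm:res}
If $\cU$ is small enough, there are real numbers $\ell_n$ with $C^{-1}\le|\ell_n|\le C$, independent of $E$, such that for all large odd $n$ and all $E\in\cU_\R$
\begin{equation}
\mu(E)-\mu_n=2\ell_n|b_n|\,(\cos\vartheta_n+\chi),\qquad |\chi|\le1/5 .
\label{eq:res}
\end{equation}
\end{lm}

\begin{proof}
For $E\in\cU$ and $u,v\in V$ put $e_j=\xi_j(u,v)-w_j(u)$ and $\Lambda_n=e_1/\partial_v\xi_1$. We claim that
\begin{equation}
C^{-1}\le|\Lambda_n|\le C .
\label{eq:two}
\end{equation}
By Lemma~\ref{lm:tan}, the real parts of $\xi_j$ and $w_j$ are both greater than $1.9$ for $j=1$, and both less than $-1.9$ for $2\le j\le n-2$.
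So $e_j$ solves a dominated recurrence for all $1\le j\le n-2$. Let $\tilde q_j$ be its ratios~(\ref{eq:q}). At the next index we have
$\re\xi_{n-1}>1.9$ and $\re w_{n-1}<-1.9$. Hence $3\le|e_{n-1}|\le2L$, and $e_j=O(\kappa^{n-j})$.

It follows that the coefficients of this recurrence differ by $O(\kappa^{n-j})$ from those of the variational equation along $\xi$. Thus
$$
|\tilde q_j-q_j|\le\tfrac13|\tilde q_{j-1}-q_{j-1}|+C\kappa^{n-j},
$$
and $\sum_j|\tilde q_j-q_j|$ is bounded. Since $|q_j|$ and $|\tilde q_j|$ are bounded below, (\ref{eq:two}) follows from
$$
\Lambda_n=\frac{e_{n-1}}{q_{n-1}}\prod_{j=1}^{n-2}\frac{\tilde q_j}{q_j}.
$$

Let $\ell_n$ be the value of $\Lambda_n$ at $E=H$, $u=v=x_0^*$. It is real. The functions $\Lambda_n$ are holomorphic and uniformly bounded, so after
reducing $\cU$ and $V$ we have $|\Lambda_n/\ell_n-1|\le1/10$.

Now let $E\in\cU_\R$. At $u=v=s_n$ the function $e_1=\Lambda_n\partial_v\xi_1$ is $O(|b_n|)$, and its first derivatives are $O(n|b_n|)$. Since
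$\partial_yG_n$ vanishes at $(s_n,s_n,s_n)$, this gives $\Phi_E'(s_n)=O(n|b_n|)$. Hence $\Phi_E(s_n)=-\mu(E)+O(n^2|b_n|^2)$. By the Taylor formula and
reversibility,
$$
-\mu_n-\Phi_E(s_n)=2\re(E_ze_1)+O(|e_1|^2)=2\re(\bar b_n\Lambda_n)+O(|b_n|^2).
$$
Since $n^2|b_n|\to0$, we obtain~(\ref{eq:res}).
\end{proof}

The right-hand side of~(\ref{eq:res}) corresponds to the term that vanishes at the global resonance of~\cite{DGG}. We cancel it by varying $\theta$.

\begin{prop}\label{pr:box}
There are non-degenerate closed intervals $J\subset(0,\pi/4)$ and $I=[a_-,a_+]\subset(0,a_0+1)$, and a number $\varepsilon_0>0$, with the following properties.
The endpoints of $J$ are not in $\pi\mathbb Q$. If $E\in\cB_\R$ and $\|E-H_{\theta,a}\|\le\varepsilon_0$ for some $(\theta,a)\in J\times I$, then
\begin{itemize}
\item[{\rm 1)}] $E\in\cU_\R$, and $E$ has an elliptic orbit;
\item[{\rm 2)}] $\mu(E)\le-\varepsilon_0$ if $a=a_-$, and $\mu(E)\ge\varepsilon_0$ if $a=a_+$.
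\end{itemize}
\end{prop}

\begin{proof}
Since $\partial_a\mu>0$, the equation $\mu(H_{\theta,a})=0$ defines a smooth curve $a=a(\theta)$ through $(0,a_0)$. Take a large odd $n$ and follow
this curve for $0\le\theta\le\pi/n$. By Lemma~\ref{lm:resc}(ii) and continuity, $e^{i\vartheta_n}=\pm e^{in\theta}$ with a constant sign. So
$\cos\vartheta_n$ equals $1$ at one end and $-1$ at the other.

By~(\ref{eq:res}) with $\mu=0$, the values of $M_n$ at the two ends have opposite signs and moduli at least $1/(C|b_n|)$, which is large. Hence $M_n=1/2$ at some
$\theta_*\in(0,\pi/n)$. By~(\ref{eq:half}) and Lemma~\ref{lm:resc}(i),(iii), the function $H_*=H_{\theta_*,a(\theta_*)}$ has an elliptic orbit.

All functions in a small ball around $H_*$ in $\cB_\R$ satisfy 1). Take $a_-<a(\theta_*)<a_+$ close to $a(\theta_*)$. Then
$\mu(H_{\theta_*,a_-})<0<\mu(H_{\theta_*,a_+})$. Finally, take a short interval $J$ around $\theta_*$ and a small $\varepsilon_0$.
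\end{proof}

\section{Nested one parameter cascades of elliptic orbits.}\label{sec:casc}

We fix $J$, $I$ and $\varepsilon_0$ from Proposition~\ref{pr:box}, and denote by $\Gamma$ the arc $\{e^{2i\theta}:\theta\in J\}$.

\begin{df}
A {\em resonant family} is a $C^1$ path $t\mapsto E_t\in\cB_\R$ on a compact interval, for which there are $\theta\in J$ and a continuous function
$M(t)\in I$ such that:
\begin{itemize}
\item[(i)] every $E_t$ has Jacobian $e^{2i\theta}$;
\item[(ii)] $\|E_t-H_{\theta,M(t)}\|\le\varepsilon_0$;
\item[(iii)] $M$ equals $a_-$ at one end of the interval and $a_+$ at the other.
\end{itemize}
Its {\em speed} is $\max_t\|dE_t/dt\|$.
\end{df}

Thus a resonant family crosses the continuation of the real tangency, and all its members have elliptic orbits. We show that a family crossing any tangency
contains rescaled resonant families.

\begin{lm}\label{lm:win}
Consider any tangency satisfying {\bf A} and {\bf B}, and let $\eta>0$. There is $n_0$ with the following property. Let $E_t$ be a $C^1$ path in $\cU_\R$ of
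functions of Jacobian $\delta$, with $\mu\le-\eta$ at one end and $\mu\ge\eta$ at the other. If $n\ge n_0$ is odd and $\delta^n\in\Gamma$, then there
is a subinterval on which $\cR_n^+E_t$ or $\cR_n^-E_t$ is a resonant family. On this subinterval $M_n\in I$ and $|\cos\vartheta_n|\ge1/2$.
\end{lm}

We call this subinterval an {\em $n$-window}.

\begin{proof}
By~(\ref{eq:mun}), the values of $M_n$ at the two ends tend to $-\infty$ and $+\infty$ as $n\to\infty$. So there is a subinterval on which $M_n$ stays in $I$ and
passes from one endpoint of $I$ to the other. There $H_{\vartheta_n,M_n}$ has simple constant orbits, and so $\cR_n^+E_t$ has a constant orbit.
The product of its multipliers is $e^{2i\vartheta_n}+o(1)$ by Lemma~\ref{lm:resc}(i), and it is $\delta^n$ by Lemma~\ref{lm:resc}(iii).

Write $\delta^n=e^{2i\theta'}$ with $\theta'\in J$. Then $e^{i\vartheta_n}=\pm e^{i\theta'}+o(1)$, and the sign is constant by continuity. For this sign,
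$\cR_n^\pm E_t=H_{\theta',M_n}+o(1)$. The last assertion holds because $0<\theta'<\pi/4$.
\end{proof}

\begin{lm}\label{lm:two}
There are constants $Q\ge2$ and $c_0>0$ with the following property. Every resonant family of speed at most $S$ has two windows at distance at least $c_0/S$
from each other, and the rescaled resonant families on them have speed at most $QS$.
\end{lm}

\begin{proof}
First we observe that for every $m$ there is $N(m)$ such that each $\delta\in\Gamma$ satisfies $\delta^n\in\Gamma$ for some odd $n\in[m,N(m)]$.
Indeed, $\delta^n$ lies in the interior of $\Gamma$ for some odd $n\ge m$. For an interior point $\delta$ this holds because the powers $\delta^{2k}$ return arbitrarily
close to $1$. For an endpoint it holds because the odd powers are dense in the circle. The condition is open in $\delta$, and $\Gamma$ is compact.

By Proposition~\ref{pr:box}, Lemma~\ref{lm:win} applies to every resonant family, with the real tangency and $\eta=\varepsilon_0$. On an $n$-window we have
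$\mu_n=O(|b_n|^2)$ and $|\cos\vartheta_n|\ge1/2$. So, by~(\ref{eq:res}), there is $m_1\ge n_0$ such that
$$
C^{-1}|b_n|\le|\mu(E_t)|\le C|b_n|
$$
on every $n$-window with $n\ge m_1$.

Take the first window with $n\in[m_1,N(m_1)]$. By Lemma~\ref{lm:resc}(i), $|\mu|\ge2\eta_1$ on it, where $\eta_1>0$ does not depend on the family. Choose
$m_2\ge m_1$ so that $|\mu|\le\eta_1$ on all $n$-windows with $n\ge m_2$, and take the second window with $n\in[m_2,N(m_2)]$. Since $|d\mu(E_t)/dt|\le CS$, the
distance between the windows is at least $\eta_1/(CS)$. Only finitely many values of $n$ are used, so the bound on the speed follows from
Lemma~\ref{lm:resc}(iv).
\end{proof}

\begin{theorem}\label{th:ell} {\bf [On infinitely many neutral cycles]}
Let $|\theta|\le\pi/2$, and suppose that $\delta=e^{2i\theta}$ is not a root of unity. There are $L,\varepsilon>0$ such that, for every real polynomial $P$ with
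$|P(y)-y^2|<\varepsilon$ on the disc $|y|\le L$, there is a compact set $\Sigma\subset\R$ of positive Hausdorff dimension with the following property.
For every $a\in\Sigma$, the map~{\rm(\ref{eq:f})} has neutral cycles of arbitrarily large minimal period.
\end{theorem}

\begin{proof}
We may assume $\theta\ge0$. Take the tangency given by Lemma~\ref{lm:tan} for this $\theta$. By {\bf C}, if $\varepsilon$ is small, then the path
$a\mapsto H_{\theta,a}+P(y)-y^2$ on a short interval around $a_0$ satisfies the assumptions of Lemma~\ref{lm:win}. The odd powers of $\delta$ are dense in the circle,
so this path has a window. We call it the window of level $0$. Let $S$ be the speed of the resonant family on it.

Apply Lemma~\ref{lm:two} repeatedly, always keeping $a$ as the parameter. We get $2^m$ disjoint closed windows of level $m$. Each carries a resonant family of speed at
most $Q^mS$, and contains two windows of level $m+1$ at distance at least $c_0Q^{-m}/S$. Let $\Sigma$ be the set of points that belong to a window of every
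level.

Read the successive choices of windows as binary digits. This defines a map of $\Sigma$ onto $[0,1]$. By the distance estimate, it is H\"older with exponent
$\log2/\log Q$. Therefore $\dim_H\Sigma\ge\log2/\log Q>0$.

Let $a\in\Sigma$. For every $m$, the corresponding member of the resonant family of level $m$ has an elliptic orbit, by Proposition~\ref{pr:box}. We lift it $m+1$ times by
Lemma~\ref{lm:resc}(iii). The result is a neutral cycle of $f_a$ of minimal period at least $3^{m+1}$.
\end{proof}

\section{On the linearization of the neutral cycles.}\label{sec:sieg}

For $|\delta|=1$ put $\omega_\delta(N)=\min_{1\le j\le N}|\delta^j-1|$. The number $\delta$ satisfies the {\em Brjuno condition} if it is not a root of unity and
$$
\sum_{k\ge1}2^{-k}\log\frac1{\omega_\delta(2^k)}<\infty .
$$
This holds for almost every $\delta$. We use the following theorem of Brjuno~\cite{Br}, see also~\cite{Po}. Let a holomorphic germ at a fixed point in $\C^2$ have
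linear part ${\rm diag}(\nu_1,\nu_2)$, with $\nu_1\nu_2\neq0$, and let
$$
\omega(N)=\min\bigl\{|\nu_1^{m_1}\nu_2^{m_2}-\nu_i|:\ i=1,2,\ \ m_1,m_2\ge0,\ \ 2\le m_1+m_2\le N\bigr\}.
$$
If $\omega(N)>0$ for all $N$ and $\sum_k2^{-k}\log(1/\omega(2^k))<\infty$, then the germ is holomorphically linearizable.

\begin{lm}\label{lm:ar}
Let $\delta=\beta^2$ satisfy the Brjuno condition, and let $\deg P\ge2$. For all $a$ outside a set of Hausdorff dimension zero, every neutral cycle of $f_a$ is
linearizable and has multiplicatively independent multipliers.
\end{lm}

\begin{proof}
Let $Z$ be the set of $\psi\in[0,2\pi]$ for which there are no $c,\tau>0$ such that
\begin{equation}
|\beta^me^{il\psi}-1|\ge c\,(|l|+|m|)^{-\tau}\qquad\mbox{for all }l,m\in\mathbb Z,\ l\ne0 .
\label{eq:dio}
\end{equation}
Fix $\tau$. Apart from a countable set, each point of $Z$ satisfies $|\beta^me^{il\psi}-1|<(|l|+|m|)^{-\tau}$ for infinitely many such pairs $(l,m)$. The pairs with
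$|l|+|m|=N$ give $O(N^2)$ intervals of length $O(N^{-\tau})$. So $\dim_HZ\le3/\tau$ for every $\tau$, that is, $\dim_HZ=0$.

The substitution $\eta_j=\beta^j\eta_j'$ in the variational equation shows that a $k$-periodic solution of~(\ref{eq:rec}) has multipliers
$\nu_{1,2}=\beta^ke^{\pm i\psi}$, where
$$
2\cos\psi=T:={\rm tr}\prod_{j=1}^k\begin{pmatrix}0&1\\-1&-P'(x_j)\end{pmatrix}.
$$
For a neutral cycle $\psi$ is real.

Consider the algebraic set $Y_k\subset\C^{k+1}$ of all $(a,x_1,\dots,x_k)$ that give $k$-periodic solutions of~(\ref{eq:rec}), now with complex $a$. The equation at an
index where $|x_j|$ is largest gives $\max_j|x_j|\le C(1+|a|)^{1/2}$. So the fibres of $Y_k$ over the $a$-plane are compact, and hence finite. Thus $Y_k$ consists of finitely many
points and irreducible curves, and $a$ is unbounded on each of these curves. As $a\to\infty$ we have $P(x_j)=a+O(|a|^{1/2})$. So all $x_j\to\infty$, and
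$|T|\sim\prod_j|P'(x_j)|\to\infty$.

Hence $T$ is non-constant on each curve. Outside a finite subset of $Y_k$ it is a local coordinate, and $a$ is locally a holomorphic function of $T$. Therefore the values of
$a$ for which some cycle, of any period, has $T\in2\cos Z$ form a set of dimension zero.

For every other $a$, each neutral cycle satisfies~(\ref{eq:dio}). For integers $m_1,m_2$ we have
$$
\nu_1^{m_1}\nu_2^{m_2}=\beta^{k(m_1+m_2)}e^{i(m_1-m_2)\psi}.
$$
If $m_1\ne m_2$, the distance from this number to $1$ is bounded below by~(\ref{eq:dio}). If $m_1=m_2$, the number equals $\delta^{km_1}$. So the multipliers are
multiplicatively independent, in particular distinct, and $\omega(N)\ge\min\{c'N^{-\tau},\,\omega_\delta(kN)\}$ for some $c'>0$. Brjuno's theorem applies.
\end{proof}

\begin{theorem}\label{th:main} {\bf [On infinitely many Siegel balls]}
Let $\delta=\beta^2$ satisfy the Brjuno condition, where $\beta=e^{i\theta}$ and $|\theta|\le\pi/2$. Then the set of $a\in\R$ for which the volume-preserving
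quadratic H\'enon map
$$
(x,y)\mapsto\bigl(y,\;\beta(a-y^2)-\delta x\bigr)
$$
has infinitely many distinct cycles of Siegel balls has positive Hausdorff dimension. For every $d\ge3$, the same holds with $y^2+\epsilon y^d$ in place of $y^2$,
for all sufficiently small real $\epsilon$.
\end{theorem}

\begin{proof}
Remove the exceptional set of Lemma~\ref{lm:ar} from the set $\Sigma$ of Theorem~\ref{th:ell}. This does not change the dimension. For each remaining $a$, the map
$f=f_a$ has linearizable neutral periodic points with multiplicatively independent multipliers, of arbitrarily large minimal period. Such a point $O$, of period $k$, has a
bounded $f^k$-invariant neighbourhood. So it lies in a component $\Omega$ of the interior of $K$, and $\Omega$ is a Siegel ball.

Let $O'\in\Omega$ be any periodic point, with $f^{kq}(O')=O'$. By Kronecker's theorem there are positive integers $m_i\equiv1\pmod q$ with
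$(\nu_1^{m_i},\nu_2^{m_i})\to(1,1)$. Then $f^{km_i}\to{\rm id}$ near $O$. The iterates are uniformly bounded on $\Omega$, so the convergence holds on all of
$\Omega$ by Vitali's theorem. Since $f^{km_i}(O')=f^k(O')$, we get $f^k(O')=O'$.

Thus the periods of the periodic points in one cycle of Siegel balls are bounded. Therefore there are infinitely many such cycles.
\end{proof}

\section{The proof of Lemma~\ref{lm:tan}.}\label{sec:proof}

We solve the recurrence by iterating square roots, as in the anti-integrable approach to the H\'enon map, see~\cite{SM}. Put $c=\cos\theta$ and $\sigma=\sin\theta$.
In each of two ranges of $\theta$ we shall specify:
\begin{itemize}
\item a closed half-line of values of $a$, and a solution $o$ of the recurrence with $o_{j+1}=\bar o_j$;
\item open half-planes $\Pi_j$, $j\ge1$, at distance $5/4$ from the origin and independent of $a$, with $o_j\in\Pi_j$ for $j\ge2$;
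\item non-empty closed sets $D_j\subset\Pi_j$, bounded uniformly in $j$.
\end{itemize}
With $D_0=[-1/2,1/2]$, they will have the following property for all $j\ge1$:
\begin{equation}
\mbox{if $x\in D_{j-1}$ and $z\in D_{j+1}$, then $a-\beta x-\bar\beta z$ has a square root $y\in D_j$.}
\label{eq:inv}
\end{equation}
To check this we often use the inequality $|\sqrt{1+\zeta}-1|\le1-\sqrt{1-|\zeta|}$, valid for $|\zeta|\le1$. With $R=|o_j|$ and $0<\rho\le R$, it shows that there is a square root
$y$ with $|y-o_j|\le\rho$ whenever
\begin{equation}
|x-o_{j-1}|+|z-o_{j+1}|\le\rho\,(2R-\rho).
\label{eq:tail}
\end{equation}

\subsection{Reduction to a change of sign.}

Assume~(\ref{eq:inv}) and fix $x_0=s\in D_0$. Taking square roots defines a map of $\prod_{j\ge1}D_j$ into itself. Since $|y+y'|\ge5/2$ for $y,y'\in\Pi_j$, this map
is a contraction with constant $4/5$ in the supremum norm. Its fixed point is a half-orbit $w_j(a,s)$ with $w_0=s$.

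We use a comparison principle. Suppose that two bounded sequences satisfy $|\eta_0|\le m_0$ and, for $j\ge1$,
$$
\tfrac52|\eta_j|\le|\eta_{j-1}|+|\eta_{j+1}|+g_j,\qquad \tfrac52m_j\ge m_{j-1}+m_{j+1}+g_j .
$$
Then $|\eta_j|\le m_j$ for all $j$, because a positive supremum of $|\eta_j|-m_j$ would be at most $4/5$ of itself.

Applied to the difference of two half-orbits, this shows that $w$ is Lipschitz in $(a,s)$. So it is real-analytic, by the implicit function theorem in $\ell^\infty$.
Applied to $w_j-o_j$, starting from $j=1$, it shows that $w_j-o_j=O(2^{-j})$. Applied to the first two derivatives in $s$, with $g_j=0$ and $g_j=2\cdot4^{-j}$
respectively, it gives
$$
|\partial_sw_j|\le2^{-j},\qquad |\partial_s^2w_j|\le\tfrac87(2^{-j}-4^{-j}).
$$
In particular $|\partial^2_sw_1|\le2/7$, and $|\partial_sw_1|\le(1+\frac14)/(2|w_1|)<1/2$. Consequently the function
$$
\Phi(s)=s^2-a+2\re(\bar\beta w_1(a,s))
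$$
has $\Phi''>0$ on $D_0$, and $\Phi'(-1/2)<0<\Phi'(1/2)$. It has a unique minimum point $s(a)$, which is interior, and $\mu(a)=-\Phi(s(a))$ is real-analytic.

Suppose that $\mu$ takes both signs on our half-line. Then it changes sign at some $a_0$. Put $x_j^*=w_j(a_0,s(a_0))$ and $x^*_{-j}=\bar x_j^*$ for $j\ge0$.
This sequence is an orbit, because the equation at $j=0$ is $\Phi(s(a_0))=0$. It satisfies {\bf A}, {\bf B} and {\bf C}. So it remains to verify~(\ref{eq:inv}) and the change
of sign, together with the additional properties for $\theta=0$.

\subsection{The case $0\le\theta\le\pi/6$.}

Let $a=h^2$ with $h\ge3/2$. Take $o_j=-R$, where $R=c+\sqrt{c^2+a}$. Since $\sqrt3/2\le c\le1$, we have
$$
R>2.59,\qquad cR\ge9/4,\qquad h+0.86\le R\le h+1.31 .
$$
Let $\Pi_1=\{\re x>5/4\}$ and $\Pi_j=-\Pi_1$ for $j\ge2$. Put $F=\{x:\re x>0,\ \re (x^2)\ge8/5\}$. For $x\in F$ we have $\re x>1.26$ and
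\begin{equation}
\re(\bar\beta x)\ge c\re x-\sigma|\im x|\ge\sqrt{(c^2-\sigma^2)\re (x^2)}\ge\sqrt{\re (x^2)/2}.
\label{eq:mink}
\end{equation}
Define
$$
\begin{array}{l}
D_1=\{x\in F:\ |x|\le h+0.9\},\\[2pt]
D_2=\{x\in -F:\ |x|\le h+1.4,\ \ |x+R|\le R-3/4\},\\[2pt]
D_j=\{x:\ |x+R|\le1/2\},\quad j\ge3 .
\end{array}
$$
Note that $h\in D_1$ and $-h\in D_2$. We check~(\ref{eq:inv}).

For $j=1$, by~(\ref{eq:mink}),
$$
\re (y^2)\ge a-\tfrac12+\sqrt{0.8}\ge a+0.39,\qquad |y|^2\le h^2+h+1.9\le(h+0.9)^2 .
$$
So the root with positive real part lies in $D_1$.

For $j=2$,
\begin{equation}
\re (y^2)\ge h^2-(h+0.9)+cR-\tfrac12\ge\tfrac85,
\label{eq:y2}
\end{equation}
and $|y|^2\le h^2+2h+2.71\le(h+1.4)^2$. For the root with negative real part,
$$
|y+R|=\frac{|y^2-R^2|}{|y-R|}\le\frac{|x+R|+1/2}{R+1.26}\le\frac{2R+0.54}{R+1.26}\le R-\frac34 .
$$

For $j\ge3$, condition~(\ref{eq:tail}) holds with $\rho=1/2$, since its left-hand side is at most $R-1/4$.

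At $a=9/4$ we have $\re (w_1^2)\ge2.64$. By~(\ref{eq:mink}), $\Phi\ge-9/4+2\sqrt{1.32}>0$, so $\mu<0$. For large $a$ we have
$\Phi(0)\le-a+2(h+0.9)<0$, so $\mu>0$.

Now let $\theta=0$. The half-orbit $w$ is real, by uniqueness. At $a=a_0$ and $s=s(a_0)$ we have $w_1^2\ge a_0-1/2+1.26$ and $a_0=s^2+2w_1\ge2\sqrt{a_0+0.76}$.
Hence $a_0>4.6$ and $w_1>2$. Since $R\ge h+1$, the first inequality in~(\ref{eq:y2}) gives $w_2^2\ge a_0-0.4>4.2$. Also $w_j\le-R+1/2<-2.09$ for $j\ge3$.
Thus $r=\inf_{j\ge1}|w_j|>2$. Differentiating the recurrence in $a$, we get $\sup_j|\partial_aw_j|\le1/(2r-2)<1/2$. Therefore $\mu'(a_0)=1-2\partial_aw_1>0$.

\subsection{The case $\pi/6\le\theta\le\pi/2$.}

Here $\sigma\ge1/2$ and $0\le c\le\sqrt3/2$. Let $a=-A$ with $A\ge4\sigma^2-1/4$. The recurrence has the solution
$$
o_j=c+(-1)^j\,it,\qquad t=\sqrt{A+3c^2},\qquad R=|o_j|=\sqrt{A+4c^2}.
$$
We have
$$
t^2\ge\tfrac{11}4+\sigma^2\ge3,\qquad R^2\ge\tfrac{15}4>1.93^2,\qquad R-t=\frac{c^2}{R+t}\le0.21 .
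$$
Let $\Pi_j=\{(-1)^j\im x>5/4\}$, and define
$$
\begin{array}{l}
D_1=\{x:\ \im x\le-1.29,\ \ |x-o_1|\le R/2-0.14\},\\[2pt]
D_j=\{x:\ |x-o_j|\le\rho_j\},\qquad \rho_j=0.25\cdot(0.3)^{j-2},\quad j\ge2 .
\end{array}
$$
Condition~(\ref{eq:tail}) holds for $j=2$, since $R/2-0.14+0.075\le R/2-1/16$. It holds for $j\ge3$, since $10/3+0.3\le2R-0.075$.

For $j=1$ write $x=s$, $z=o_2+e$ with $|e|\le1/4$, and $y=-i\zeta$. Then
$$
\zeta^2=B+\beta s+\bar\beta e,\qquad B=A+\bar\beta o_2=A+c^2+\sigma t+ic(t-\sigma).
$$
We have $\re B\ge\frac34+3\sigma^2+\sigma t\ge2.366$. Hence $\re(\zeta^2)\ge2.366-0.434-0.25>1.29^2$, and we take the root with $\re\zeta\ge1.29$. Further,
$|s-o_0|^2\le R^2+c+\frac14\le(R+0.28)^2$. Therefore
$$
|y-o_1|=\frac{|y^2-o_1^2|}{|y+o_1|}\le\frac{R+0.53}{1.29+t}\le\frac{R+0.53}{R+1.08}\le\frac R2-0.14 .
$$
The last inequality holds at $R=1.93$, and its right-hand side grows faster than its left-hand side. This proves~(\ref{eq:inv}).

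For large $A$ we have $\Phi\ge A-3R>0$, so $\mu<0$. It remains to show that $\Phi(0)<0$ at $A=4\sigma^2-1/4$. Writing $w_1(a,0)=-i\zeta$, we have
$$
\Phi(0)=A-2\re\bigl((\sigma+ic)\zeta\bigr),\qquad |\zeta^2-B|\le1/4 .
$$
Let $\zeta_0$ be the square root of $B$ with positive real part. Then $\re\zeta_0\ge\sqrt{\re B}\ge1.538$ and $\re\zeta\ge\sqrt{2.116}\ge1.454$. So
$$
2|\zeta-\zeta_0|\le\frac{0.5}{1.538+1.454}\le0.168 .
$$
At this value of $A$ we have $t^2=11/4+\sigma^2$. Hence $t-\sigma$ decreases and $\sigma(t-\sigma)$ increases with $\sigma$. Their values at $\sigma=1/2$ give
$t-\sigma\le1.2321$ and $\sigma(t-\sigma)\ge0.616$. The first bound yields
$$
2c\im\zeta_0=\frac{c^2(t-\sigma)}{\re\zeta_0}\le\frac{0.75\cdot1.2321}{1.538}\le0.601 .
$$
The second yields
$$
\re B-\Bigl(2\sigma+\frac{0.265}\sigma\Bigr)^2=\sigma(t-\sigma)-0.31-\frac{0.265^2}{\sigma^2}\ge0.616-0.31-0.281>0,
$$
so that $2\sigma\re\zeta_0\ge4\sigma^2+0.53$. Altogether,
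$$
\Phi(0)\le\bigl(4\sigma^2-0.25\bigr)-\bigl(4\sigma^2+0.53\bigr)+0.601+0.168<0 .
$$
Thus $\mu>0$ at this parameter, and Lemma~\ref{lm:tan} is proved. \qed

\end{document}
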